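\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathop{\mathbf{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\tr}{\operatorname{tr}}

\title{On Learning Parities with Many Passes and Quantum Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the memory needed to learn an unknown $x \in \F_2^n$ from a stream of $T \geq n$ random linear equations. We show that a learner which reads the stream $p$ times and keeps $s$ bits or qubits must have $ps = \Omega(n^2/\log^2(2T/n))$. For polynomially many samples, this determines the optimal memory within a factor $O(\log^2 n)$ for every $p \leq n$. To our knowledge, earlier superlinear lower bounds in this regime reached only about $\log\log n$ passes (Lyu, Tal, Wu, and Yang, FOCS 2023), and allowed only $O(n)$ qubits in the memory (Liu, Raz, and Zhan, STOC 2023).
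\end{abstract}

\section{Introduction}

Let $x \in \F_2^n$ be an unknown vector. In \emph{parity learning}, one sees samples $(a_1,b_1), \dots, (a_T,b_T)$, where the $a_t \in \F_2^n$ are independent and uniform and $b_t = \langle a_t, x\rangle$, and one has to find $x$. This is the standard example of a problem that is hard for statistical queries~\cite{Kea98} and yet easy: Gaussian elimination solves it from $O(n)$ samples.

Elimination stores a basis of equations, which takes $\Theta(n^2)$ bits, although the answer has only $n$. Steinhardt, Valiant, and Wager~\cite{SVW16}, who related statistical queries to learning under memory and communication constraints, conjectured that this cost is inherent. Loosely put:
\begin{center}
\emph{A learner that cannot afford linear algebra cannot learn parities \\ from any reasonable number of samples.}
\end{center}
What a learner can afford depends on how often it may read its data and on what kind of memory it has. This leads to the following problem.

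\begin{problem}[Parity learning with bounded memory]\label{prob:main}
A learner reads the samples $p$ times, always in the same order, and keeps $s$ bits or qubits between consecutive samples. For which pairs $(p,s)$ can it find $x$ with probability $2/3$ from $n^{O(1)}$ samples?
\end{problem}

Raz resolved the case of one pass and classical memory.

\begin{theorem}[\cite{Raz16}]
There is a constant $c>0$ such that every classical one-pass algorithm for parity learning needs $cn^2$ bits of memory or $2^{cn}$ samples.
\end{theorem}

Both restrictions have been hard to remove. For two passes, Garg, Raz, and Tal~\cite{GRT19} showed that $\Omega(n^{3/2})$ bits or $2^{\Omega(\sqrt n)}$ samples are needed. Lyu, Tal, Wu, and Yang~\cite{LTWY23} extended Raz's theorem to any constant number of passes. Their bounds deteriorate quickly with $p$ and reach about $\log \log n$ passes. Liu, Raz, and Zhan~\cite{LRZ23} showed that Raz's theorem survives if the one-pass learner also has $cn$ qubits. These are the strongest results we know of, and they leave two questions open:
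\begin{enumerate}
\item How much memory is needed with many passes, say $p = \log n$ or $p = \sqrt n$?
\item Does a quantum learner need substantially more than $n$ qubits, even with one pass?
\end{enumerate}
We answer both questions for polynomially many samples, up to a factor $O(\log^2 n)$.

\subsection{Our results}

\paragraph{Many passes.} Our main result is a single trade-off between passes, memory, and samples. Logarithms are in base two.

\begin{theorem}\label{thm:intro}
If a $p$-pass algorithm with $s$ qubits of memory learns $n$-bit parities from $T \geq n$ samples with probability at least $2/3$, then
\[ ps = \Omega\left( \frac{n^2}{\log^2 (2T/n)} \right). \]
\end{theorem}

For every $1 \leq p \leq n$, the block Wiedemann method~\cite{Cop94} learns with $O(n^2/p)$ classical bits and $O(n)$ samples (Proposition~\ref{prop:wiedemann}). The least feasible $s$ in Problem~\ref{prob:main} therefore lies between $\Omega(n^2/(p\log^2 n))$ and $O(n^2/p)$, for classical and quantum memory alike. For example, a learner with $n^{1.4}$ bits and $\sqrt n$ passes needs $2^{\Omega(n^{0.05})}$ samples.

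\paragraph{Quantum memory.} Taking $p=1$ answers the second question: polynomially many samples require $\Omega(n^2/\log^2 n)$ qubits. In fact, the learner cannot even tell the samples from uniformly random strings (Corollary~\ref{cor:stream}). This has a consequence for Raz's encryption scheme~\cite{Raz16}, which encrypts the $t$-th message bit $M_t$ as $(a_t, \langle a_t,x\rangle + M_t)$. Adding fixed bits $M_t$ preserves the uniform distribution, so we obtain the following.

\begin{corollary}
Fix $0<\gamma\leq 1/2$. Under a uniform $n$-bit key, a streaming adversary with $n^{2-2\gamma}$ qubits distinguishes the encryptions of two given messages of length $2^{\Omega(n^{\gamma})}$ with advantage at most $2^{-\Omega(n^{1-\gamma})}$.
\end{corollary}

\paragraph{Limitations.} Our lower bound on the number of samples is $n \cdot 2^{\Omega(n/\sqrt{ps})}$, which is not exponential in $n$. It does not replace the bounds of~\cite{Raz16,LTWY23,LRZ23} in their ranges, and we do not settle whether $o(n^2)$ qubits force $2^{\Omega(n)}$ samples. Our proof uses only the amount of communication between an interval of the stream and the rest. Any such proof must lose at least one factor of $\log(T/n)$ (Proposition~\ref{prop:protocol}).

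\subsection{Techniques}

Our two-party bound resembles the statistical query lower bound for Schatten norms of Li, Nikolov, Razenshteyn, and Waingarten~\cite{LNRW19}. They plant a rank-one sign pattern along a random permutation and bound the response of an arbitrary test in three steps. First, the random location damps the response level by level, because a random permutation is unlikely to send a given set to another given set. Second, the damping leaves room to \emph{amplify} the planted pattern, by a noise operator with parameter larger than one, while the response stays bounded. Third, hypercontractivity turns this bound into a strong one at the true strength.

Our argument has three similar steps over $\F_2$. The planted object is a subspace shared by two parts of the stream, and each part sees it only inside a larger random subspace, which we call a \emph{mask}. The level of a Fourier character is its rank. Level $r$ is damped because a random subspace is unlikely to contain a given $r$-dimensional one. We amplify by sharing more dimensions, and we return to the true strength by interpolation. If each mask has $3d$ unshared dimensions, the outcome is that about $d^2$ qubits of communication are needed to notice the shared part (Lemma~\ref{lem:two}).

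The obstacle is that the actual stream has no masks. Once $T \gg n$, each half of it determines $x$, so the direct two-party reduction gives nothing. Our main observation is that masks can be added unnoticed. To detect a mask on one half of the stream is to solve a problem of the same kind, with half as many samples and slightly smaller dimension. By induction this is impossible, so we may mask both halves and apply the two-party bound. Each doubling of the number of samples costs $O(\sqrt{ps})$ dimensions, which allows $\Omega(n/\sqrt{ps})$ doublings.

The new step is this recursion (Lemma~\ref{lem:window}). We do not claim the two-party bound as new. Quadratic communication bounds for linear algebra over finite fields were proved by Sun and Wang~\cite{SW12}, and Lemma~\ref{lem:two} is close to the bounds of Sherstov and Storozhenko~\cite{SS24} for rank and subspace intersection. We give a short proof in the form we need. It uses Razborov's passage from quantum protocols to polynomials~\cite{Razb03}, and interpolation at geometrically spaced points as in Koiran, Nesme, and Portier~\cite{KNP05}. The shape of the recursion recalls the generator of Impagliazzo, Nisan, and Wigderson~\cite{INW94}. Dinur~\cite{Din20} earlier combined a hybrid argument with communication complexity to prove multi-pass indistinguishability for a different problem.

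\section{Preliminaries}

Random variables are set in boldface. For a subspace $V \leq \F_2^N$, we write $V^\perp$ for its annihilator under the standard inner product, so that $\dim V^\perp = N - \dim V$. The column space of a matrix $A$ is $\col A$. We use the bound $\prod_{u \geq 1}(1-2^{-u}) > 1/4$ several times.

\begin{definition}
A \emph{$(p,s)$-algorithm} for $T$ samples consists of an $s$-qubit register in a fixed initial state, a quantum channel $\Phi_{i,t,y}$ on the register for every pass $i \in [p]$, position $t \in [T]$ and sample value $y$, and a final measurement. On input $(y_1,\dots,y_T)$ it applies
\[ \Phi_{1,1,y_1}, \dots, \Phi_{1,T,y_T},\ \Phi_{2,1,y_1}, \dots, \Phi_{p,T,y_T} \]
in this order, and outputs the result of the measurement.
\end{definition}

The channels and the measurement are arbitrary, so computation between samples is free. Classical randomized algorithms with $s$ bits are a special case. The success probability of a learner is taken over a uniform $\bm x$, the samples, and the measurement. We prove the lower bound in a stronger model.

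\begin{definition}
In a \emph{protocol}, party $t \in [T]$ holds the sample $y_t$ and an unbounded private quantum workspace. The parties start in a product state and exchange qubits according to a fixed schedule. At the end, a designated party measures and accepts or rejects. The protocol has \emph{cost} $C$ if, for every interval $I \subseteq [T]$, at most $C$ qubits pass between the parties in $I$ and those outside $I$.
\end{definition}

A $(p,s)$-algorithm with a one-bit output is a protocol of cost $2ps$, since in each pass the register enters and leaves an interval at most once.

In the \emph{planted} distribution, $\bm x \in \F_2^n$ is uniform and the samples are independent copies of $(\bm a, \langle \bm a, \bm x\rangle)$. In the \emph{null} distribution, the samples are independent and uniform in $\F_2^{n+1}$. The \emph{advantage} of a protocol is the absolute difference between its two acceptance probabilities. By averaging, our bounds on the advantage also hold with shared randomness.

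We need one standard property of protocols.

\begin{lemma}[\cite{Yao93,Kre95}]\label{lem:factor}
Fix a protocol of cost $C$ and an interval $I$. Let $y$ denote the samples in $I$ and $z$ the other samples. The acceptance probability equals $\sum_{h=1}^{4^C} \phi_h(z)\psi_h(y)$ for some complex-valued functions with $|\phi_h|, |\psi_h| \leq 1$.
\end{lemma}

\begin{proof}
Dilate all local channels to isometries. After $c$ qubits have crossed the boundary of $I$, the joint state has the form $\sum_{\pi \in \{0,1\}^c} u_\pi(z) \otimes v_\pi(y)$ with $\|u_\pi\|, \|v_\pi\| \leq 1$. Indeed, operations within one side preserve this form. When a qubit enters $I$, write $u_\pi = \sum_{e \in \{0,1\}} u_{\pi e} \otimes |e\rangle$ and set $v_{\pi e} = |e\rangle \otimes v_\pi$. A qubit leaving $I$ is treated symmetrically. The acceptance probability is $\sum_{\pi,\pi'} \langle u_\pi, E u_{\pi'}\rangle \langle v_\pi, E' v_{\pi'}\rangle$, where one of $E,E'$ is the accepting measurement operator and the other is the identity.
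\end{proof}

\section{Upper bounds}

This section only serves to calibrate the lower bound. Both arguments adapt known methods.

\subsection{Learning using many passes}

\begin{proposition}[after~\cite{Cop94}]\label{prop:wiedemann}
For every $1 \leq k \leq n$, a classical algorithm learns parities with probability $2/3$ using $O(n)$ samples, $O(n/k)$ passes, and $O(nk)$ bits.
\end{proposition}

Together with one-pass Gaussian elimination, this gives $s = O(n^2/p)$ for all $1 \leq p \leq n$.

\begin{proof}
Write the first $n$ samples as $\bm A \bm x = \bm b$, and let $h = \lceil n/k \rceil$. Draw uniform $\bm U, \bm V \in \F_2^{n\times k}$. Let $\bm K$ and $\bm K'$ consist of the first $n$ columns of
\[ [\bm V, \bm A \bm V, \dots, \bm A^{h-1}\bm V] \qquad\text{and}\qquad [\bm U, \bm A^\top \bm U, \dots, (\bm A^\top)^{h-1}\bm U], \]
respectively. One pass multiplies a stored matrix by $\bm A$. So in $O(h)$ passes we can record $\bm U^\top \bm A^i \bm V$ and $\bm U^\top \bm A^i \bm b$ for all $i<2h$, using $O(nk)$ bits. These determine the system $\bm K'^\top \bm A \bm K c = \bm K'^\top \bm b$. If $\bm A, \bm K, \bm K'$ are invertible, its unique solution satisfies $\bm K c = \bm x$, and $h$ more passes compute $\bm K c$.

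Let $\bm v_1,\dots,\bm v_k$ be the columns of $\bm V$, and let $\bm v_{i+k} = \bm A \bm v_i$. Given linearly independent $\bm v_1,\dots,\bm v_{i-1}$, the vector $\bm v_i$ is uniform. Hence $\bm K$ is invertible with probability greater than $1/4$. Given this, $\bm v_{n+1},\dots,\bm v_{n+k}$ are independent and uniform, so $\bm A$ is invertible with probability greater than $1/4$.

Let $g(A)$ be the probability that $\bm K$ is invertible given $\bm A = A$, and set $g(A)=0$ for singular $A$. We have shown $\Ex g(\bm A) > 1/16$. Since $A^\top$ is similar to $A$, all three matrices are invertible with probability $\Ex g(\bm A)^2 > 1/256$. Finally, run $500$ copies in parallel on disjoint blocks of samples, and test the candidates on $20$ further samples. The probability of failure is at most $(255/256)^{500} + 500\cdot 2^{-20} < 1/3$.
\end{proof}

\subsection{Protocols with subquadratic cost}

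The next protocol eliminates coordinates block by block, in the spirit of~\cite{BKW03}.

\begin{proposition}\label{prop:protocol}
For every $1 \leq h \leq n$, there is a classical protocol with at most $2^h n$ parties, cost $O(n^2/h)$, and advantage $1/2$.
\end{proposition}

\begin{proof}
Let $\ell = \lceil n/h\rceil$, use $2^h \ell$ parties, and split the $n$ coordinates into $h$ blocks of size at most $\ell$. After stage $i$, the parties form groups of $2^i\ell$ consecutive members. Each group has $\ell$ linearly independent coefficient vectors $c$, supported on the group, for which $\sum_t c_t a_t$ vanishes on the first $i$ blocks. Each party knows its own coefficients. At stage $0$ we take the unit vectors.

In stage $i$, adjacent groups merge in pairs. A running sum along the merged group computes block $i$ of its $2\ell$ combinations. This block imposes at most $\ell$ linear conditions, so the last party can choose $\ell$ independent combinations that satisfy them. It sends its choice back along the group. A stage uses $O(\ell^2)$ bits between any two neighbors, so the total cost is $O(h\ell^2)$.

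In the end we have a vector $c \neq 0$ that depends only on the $a_t$ and satisfies $\sum_t c_t a_t = 0$. Accept if $\sum_t c_t b_t = 0$. This has probability $1$ in the planted case and $1/2$ in the null case.
\end{proof}

\section{Lower bounds for multi-pass quantum learners}

The goal of this section is the following quantitative statement.

\begin{theorem}\label{thm:main}
Let $n,d,L$ be positive integers with $10dL \leq n$. Every protocol with $T \leq 2^{L-1} n$ parties and cost $C \leq d^2/2$ has advantage at most $87 \cdot 4^L \cdot 2^{-d}$.
\end{theorem}

\begin{corollary}\label{cor:stream}
Let $n \leq ps \leq n^2/900$. Every $(p,s)$-algorithm for $T \leq n \cdot 2^{\,n/(30\sqrt{ps})-2}$ samples has advantage at most $87\cdot 2^{-1.9\sqrt{ps}}$.
\end{corollary}

\begin{proof}
Take $d = \lceil 2\sqrt{ps}\,\rceil$ and $L = \lfloor n/(10d)\rfloor$. Since $d \leq 3\sqrt{ps} \leq n/10$, we have $L \geq 1$ and $T \leq 2^{L-1}n$. The cost is $2ps \leq d^2/2$, so Theorem~\ref{thm:main} applies. Finally, $d^2 \geq 4n$ gives $2L \leq d/20$, and hence $4^L 2^{-d} \leq 2^{-0.95 d}$.
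\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Let $\rho_x$ be the learner's final state when the secret is $x$, and let $\{E_x\}$ be its measurement. The success probability is $2^{-n}\sum_x \tr(E_x\rho_x) \leq 2^{-n}\sum_x \tr E_x = 2^{s-n}$, so $s \geq n$. We may assume $ps \leq n^2/900$, as otherwise we are done. In particular, $ps \geq n \geq 900$.

Append one more sample $(\bm a,\bm b)$, which is ignored until the end of the last pass. At that point, measure to obtain the learner's answer $\hat{\bm x}$, and accept if $\bm b = \langle \bm a, \hat{\bm x}\rangle$. The acceptance probability is $\frac12 + \frac12\Pr[\hat{\bm x} = \bm x]$ in the planted case and $\frac12$ in the null case. This is a $(p,s)$-algorithm for $T+1$ samples with advantage at least $1/3$. By Corollary~\ref{cor:stream},
\[ \frac{n}{30\sqrt{ps}} < 2 + \log\frac{T+1}{n} \leq 3\log\frac{2T}{n}. \qedhere \]
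\end{proof}

\paragraph{Description of the lower bound instance}
The induction needs a larger family of distributions than the two we want to compare. Fix $n,d,L$ as in Theorem~\ref{thm:main} and $N \in \{n,n+1\}$. Fix a protocol of cost $C \leq d^2/2$ whose samples lie in $\F_2^N$.

Let $I$ be an interval, $z$ an assignment to the samples outside $I$, and $V \leq \F_2^N$ a subspace. We write $f_{I,z}(V)$ for the acceptance probability when the samples outside $I$ equal $z$ and the samples in $I$ are independent and uniform in $V^\perp$. To \emph{mask} a subspace $U$ with $j$ vectors means to replace it by
\[ U + \spn(\bm w_1,\dots,\bm w_j), \]
where the $\bm w_i \in \F_2^N$ are independent and uniform. Thus masking imposes $j$ random linear constraints, common to all samples of the interval. Set
\[ T_0 = \lceil n/2\rceil, \qquad m_i = 3d(L-i)+1, \qquad \eps_0 = 2^{-d}, \qquad \eps_i = 4\eps_{i-1} + 82\cdot 2^{-d}. \]
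Solving the recurrence gives $\eps_L \leq 29\cdot 4^L\cdot 2^{-d}$. The main lemma says that masking an interval goes unnoticed.

\begin{lemma}\label{lem:window}
Let $0 \leq i \leq L$, and let $I$ be an interval with $|I| \leq 2^i T_0$. For every $z$, every subspace $U \leq \F_2^N$, and every integer $j \geq 0$ with $\dim U + j \leq m_i$,
\[ \Big| f_{I,z}(U) - \Ex f_{I,z}\big(U + \spn(\bm w_1,\dots,\bm w_j)\big) \Big| \leq \eps_i. \]
\end{lemma}

\begin{proof}
We use induction on $i$. The step relies on Lemma~\ref{lem:two}, which is proved below.

\emph{Base case.} Let $i=0$. The vectors $\bm w_1,\dots,\bm w_j$ induce independent uniform linear functionals on $U^\perp$. So, with or without the mask, the joint law of the samples in $I$ is invariant under invertible linear maps of $U^\perp$. Conditioned on linear independence, both laws are therefore uniform over the independent $|I|$-tuples in $U^\perp$.

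In both cases the samples are drawn from a subspace of dimension at least $N-m_0$, so they are dependent with probability at most $2^{T_0+m_0-N}$. This bounds the total variation distance between the two laws. It is at most $2^{-d}$, because $m_0 + d \leq 5dL \leq \lfloor n/2\rfloor \leq N - T_0$.

\emph{Inductive step.} Let $i \geq 1$. If $|I| \leq 2^{i-1}T_0$, the claim follows from the case $i-1$. Otherwise, split $I$ into intervals $I_1,I_2$ of length at most $2^{i-1}T_0$. Let $F(V_1,V_2)$ be the acceptance probability when the samples in $I_1$ are uniform in $V_1^\perp$, those in $I_2$ are uniform in $V_2^\perp$, and the others equal $z$. Then $f_{I,z}(V) = F(V,V)$.

For fixed $V_2$, the function $F(\cdot,V_2)$ is an average of functions $f_{I_1,z'}$. It therefore satisfies the inequality of the lemma with parameters $m_{i-1}$ and $\eps_{i-1}$. The same holds for $F(V_1,\cdot)$ when $V_1$ is fixed.

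Let $m = m_{i-1} - \dim U$, so that $j \leq m-3d$. For $A,B \in \F_2^{N\times m}$, define
\[ G(A,B) = F(U + \col A,\ U + \col B). \]
For $0 \leq k \leq m$, let $P(k) = \Ex G(\bm A,\bm B)$, where $\bm A$ and $\bm B$ have the same first $k$ columns $\bm w_1,\dots,\bm w_k$, and all $2m-k$ columns involved are independent and uniform.

Condition on $W = U + \spn(\bm w_1,\dots,\bm w_k)$, and note that $\dim W + (m-k) \leq m_{i-1}$. Start from $F(W,W)$. Mask the first argument with the last $m-k$ columns of $\bm A$. Then, for each value of those columns, mask the second argument with the last $m-k$ columns of $\bm B$. Each of these two steps changes the expectation by at most $\eps_{i-1}$. Averaging over $W$ gives
\begin{equation}\label{eq:hybrid}
\Big| \Ex f_{I,z}\big(U + \spn(\bm w_1,\dots,\bm w_k)\big) - P(k) \Big| \leq 2\eps_{i-1}.
\end{equation}

Next, apply Lemma~\ref{lem:factor} to the interval $I_2$. Given $A$ and $B$, the samples in $I_1$ and in $I_2$ are independent. The law of the former depends only on $A$, and the law of the latter only on $B$. Averaging each factor over its own samples, we obtain
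\[ G(A,B) = \sum_{h=1}^{4^C} \phi_h(A)\psi_h(B), \qquad |\phi_h|,|\psi_h| \leq 1. \]
Since $4^C \leq 2^{d^2}$, Lemma~\ref{lem:two} gives $|P(j)-P(0)| \leq 82\cdot 2^{-d}$. Combining this with~\eqref{eq:hybrid} for $k=0$ and $k=j$ bounds the desired difference by $4\eps_{i-1} + 82\cdot 2^{-d} = \eps_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha_*$ be the acceptance probability under the null distribution. For $e \in \{0,1\}$, let $\alpha_e$ be the acceptance probability when $\bm x \in \F_2^n$ is uniform and the samples are uniform in $\spn((\bm x,e))^\perp$. The case $e=1$ is the planted distribution.

Since $T \leq 2^L T_0$ and $m_L = 1$, we may apply Lemma~\ref{lem:window} with $N=n+1$, $i=L$, $I=[T]$, $U=\{0\}$, and $j=1$. This gives
\[ \left| \tfrac12(\alpha_0+\alpha_1) - \alpha_* \right| \leq \eps_L. \]
In the case $e=0$, a sample consists of a uniform vector orthogonal to $\bm x$ and an independent uniform bit. Consider the protocol on $\F_2^n$ in which every party appends a private random bit to its sample and then follows the given protocol. It has the same cost, so Lemma~\ref{lem:window} with $N=n$ gives $|\alpha_0-\alpha_*| \leq \eps_L$. Hence $|\alpha_1-\alpha_*| \leq 3\eps_L \leq 87\cdot 4^L\cdot 2^{-d}$.
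\end{proof}

It remains to prove the two-party bound used in the inductive step.

\begin{lemma}\label{lem:two}
Let $d \geq 1$ and $m \geq 3d$. Suppose that $G \colon \F_2^{N\times m}\times\F_2^{N\times m} \to [0,1]$ depends only on the column spaces of its two arguments, and that
\[ G(A,B) = \sum_{h=1}^{\Gamma}\phi_h(A)\psi_h(B), \qquad |\phi_h|,|\psi_h| \leq 1, \qquad \Gamma \leq 2^{d^2}. \]
Let $P(k) = \Ex G(\bm A,\bm B)$, where $\bm A,\bm B$ share their first $k$ columns and are otherwise independent and uniform. Then $|P(j)-P(0)| \leq 82\cdot 2^{-d}$ for all $0 \leq j \leq m-3d$.
\end{lemma}

The following estimate turns a constant bound at amplified strengths into a small variation at the true strength.

\begin{lemma}\label{lem:interp}
Let $Q$ be a real polynomial of degree at most $d$, let $\theta_0>0$, and put $\theta_i = 2^i \theta_0$. If $|Q(\theta_i)| \leq 2$ for $i=0,\dots,d$, then $|Q(\theta)-Q(0)| \leq 40\,\theta/\theta_0$ for all $0 \leq \theta \leq \theta_0$.
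\end{lemma}

\begin{proof}
The Lagrange basis polynomials for the nodes $\theta_0,\dots,\theta_d$ are $\ell_i(\theta) = \ell_i(0)\prod_{h\neq i}(1-\theta/\theta_h)$, where
\[ |\ell_i(0)| = \prod_{u=1}^{i}\frac{1}{2^u-1}\ \prod_{u=1}^{d-i}\frac{1}{1-2^{-u}}. \]
The second product is less than $4$. The first products sum over $i$ to at most $1+1+\frac13+\frac19+\dots = \frac52$. Thus $\sum_i |\ell_i(0)| \leq 10$. For $0\leq \theta \leq \theta_0$, we also have
\[ 0 \leq 1-\prod_{h\neq i}(1-\theta/\theta_h) \leq \sum_h \theta/\theta_h \leq 2\theta/\theta_0. \]
Substituting into $Q(\theta)-Q(0) = \sum_i Q(\theta_i)\,(\ell_i(\theta)-\ell_i(0))$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
\emph{Damping.} We first move the shared columns to a random location. Let $\bm K \leq \F_2^m$ be a uniform subspace of dimension $k$. Let $\bm R \in \F_2^{N\times m}$ have independent rows that are uniform in $\bm K^\perp$, and let $\bm A \in \F_2^{N \times m}$ be uniform and independent of $(\bm K,\bm R)$. We claim that
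\[ P(k) = \Ex G(\bm A,\bm A+\bm R). \]
To see this, fix $\bm K = K$ and an invertible $m\times m$ matrix $S$ whose first $k$ columns span $K$. The matrices $\bm A S$ and $(\bm A+\bm R)S$ share their first $k$ columns and are otherwise independent and uniform. Multiplying by $S$ does not change column spaces, which proves the claim.

Expand $\phi_h$ and $\psi_h$ in the characters $\chi_\xi(A) = (-1)^{\tr(\xi^\top A)}$, where $\xi \in \F_2^{N\times m}$. Since $\bm A$ is uniform,
\[ P(k) = \sum_{h}\sum_\xi \hat\phi_h(\xi)\,\hat\psi_h(\xi)\, \Ex \chi_\xi(\bm R). \]
Given $\bm K$, the expectation of $\chi_\xi(\bm R)$ is $1$ if the row space of $\xi$ lies in $\bm K$, and $0$ otherwise. If $\xi$ has rank $r$, the first event has probability $\Lambda_r(2^k)$, where
\[ \Lambda_r(\theta) = \prod_{i=0}^{r-1}\frac{\theta-2^i}{2^m-2^i}. \]
Group the characters by rank and take real parts. By Cauchy--Schwarz and Parseval's identity, $\sum_\xi |\hat\phi_h(\xi)\hat\psi_h(\xi)| \leq 1$ for each $h$. Hence there are real numbers $c_r$, not depending on $k$, such that
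\begin{equation}\label{eq:levels}
P(k) = \sum_{r=0}^m c_r \Lambda_r(2^k), \qquad \sum_{r=0}^m |c_r| \leq 2^{d^2}.
\end{equation}
For integers $0\leq k\leq m$, the levels are damped geometrically:
\begin{equation}\label{eq:damp}
0 \leq \Lambda_r(2^k) \leq 2^{-r(m-k)}.
\end{equation}
Indeed, $\Lambda_r(2^k)=0$ if $r>k$, and otherwise each of its factors lies in $[0,2^{k-m}]$.

\emph{Amplification.} Let $Q = \sum_{r\leq d} c_r\Lambda_r$, a polynomial of degree at most $d$. By~\eqref{eq:levels} and~\eqref{eq:damp}, every integer $0 \leq k\leq m-d$ satisfies
\begin{equation}\label{eq:trunc}
|P(k)-Q(2^k)| \leq 2^{d^2}\cdot 2^{-d(d+1)} = 2^{-d}.
\end{equation}
This range extends $2d$ dimensions beyond the values we need to compare. Since $P(k) \in [0,1]$, we get $|Q(2^k)| \leq 2$ at the $d+1$ amplified strengths $k=m-2d,\dots,m-d$.

\emph{Return to the true strength.} Apply Lemma~\ref{lem:interp} with $\theta_0 = 2^{m-2d}$. Both $1$ and $2^j$ are at most $2^{-d}\theta_0$, so $Q(1)$ and $Q(2^j)$ are each within $40\cdot 2^{-d}$ of $Q(0)$. Together with~\eqref{eq:trunc} for $k=0$ and $k=j$, this gives $|P(j)-P(0)| \leq 82\cdot 2^{-d}$.
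\end{proof}

\end{document}
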